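\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\irr}{\Pi_{\rm irr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large Persistent Currents for an Interacting\\[6pt]
Lattice Bose Gas without a Spectral Gap}\\[20pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that the half-filled hard-core Bose gas on a periodic lattice of side
$L$ and dimension $d\ge3$ carries persistent currents. Its Gibbs state at a fixed
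low temperature, or its ground state, is set in motion along a lattice diagonal and
then follows the exact Schr\"odinger evolution. Although the particle current is
not a conserved quantity, a fixed fraction of it survives up to times
$\exp(cL^{d-2}\ln L)$. The exponent has the order of the energy of a vortex
spanning the sample. The proof consists of constructing a circulation observable
and showing that it is quantised and almost conserved, for flow in any direction.
\end{abstract}

\section{Introduction}

Much of the interest in Bose-Einstein condensation (BEC) comes from superfluid
helium, which keeps flowing once it is set in motion around a ring. London
\cite{london} postulated a gap in the one-particle spectrum to account for some
properties of this liquid. Lauwers, Verbeure and Zagrebnov \cite{lvz} proved that
a large gap of this kind makes BEC stable against a two-body interaction, and asked
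what remains when the gap is closed. For condensation itself there are now good
answers. It was proved for hard-core lattice bosons at half filling in
\cite{dls,kls,alssy}, and recently for the dilute hard-sphere gas in \cite{oai}.

In this paper we turn to the flow. Superfluidity has two meanings \cite{leggett}.
The first is an equilibrium property, the response of the free energy to a twist of
the boundary condition. It was established in the Gross-Pitaevskii limit in
\cite{lsy}. The second is the persistence of a current which is \emph{not} in
equilibrium. Its accepted explanation is that the circulation is quantised, and
changes only if a vortex crosses the whole sample \cite{feynman,langer}.

The mathematical results on the second property which we know concern stability
against elementary excitations \cite{sewell}, local minimisers of Ginzburg-Landau
functionals \cite{rs,almeida}, and a classical stochastic chain whose temperature
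vanishes with its length \cite{cosco}. We know of no earlier derivation of
persistent currents from a many-body Schr\"odinger equation at fixed interaction
and temperature, in a system whose current is not conserved. We give one for the
standard lattice model of helium \cite{mm}.

First we define the system. Let $\Lambda=(\Z/L\Z)^d$, with $L$ even, $d\ge3$ and
$V=L^d$. Each site carries spin operators $S^1_x,S^2_x,S^3_x$ of magnitude
$s\in\{\frac12,1,\dots\}$, and we put $a_x=S^1_x+\ii S^2_x$ and $n_x=s-S^3_x$. For
$s=\frac12$ these are the annihilation and number operators of hard-core bosons.
In general a site holds at most $2s$ particles. Define self-adjoint operators
$T_i,J_i$ and the Hamiltonian by
\begin{equation}\label{H}
\sum_{x\in\Lambda}a_x^*a_{x+e_i}=T_i+\ii J_i,\qquad H=-\sum_{i=1}^dT_i .
\end{equation}
Here $J_i$ is the total particle current in direction $i$. It does not commute with
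$H$. For $s=\frac12$ it is even known that the model has no non-trivial local
conserved quantities \cite{st}.

Let $\rho=\e^{-\beta H}/Z$ be the Gibbs state, with expectation
$\langle\cdot\rangle$. The case $\beta=\infty$ is defined as a limit at fixed $L$.
We set the gas in motion by imprinting a phase with winding vector $w\in\Z^d$:
\begin{equation*}
U_w=\exp\Big(\ii\sum_x(k\cdot x)\,n_x\Big),\quad k=\frac{2\pi w}L,\qquad
\rho_w(t)=\e^{-\ii tH}U_w\,\rho\,U_w^*\e^{\ii tH}.
\end{equation*}
Our bound involves the integral
\begin{equation*}
I_d=\int_{[-\pi,\pi]^d}\frac{\dd q}{(2\pi)^d}\,\max(\gamma_q,0)
\sqrt{\frac{1+\gamma_q}{1-\gamma_q}},\qquad
\gamma_q=\frac1d\sum_{i=1}^d\cos q_i .
\end{equation*}
One has $I_3=0.350$ to three decimals \cite{kls,bu}. The integrand is a convex
function of $\gamma_q$, so $I_d\le I_3$ by Jensen's inequality. Hence
$1-\sqrt2\,I_d/s>0$ for all $d\ge3$ and all $s\ge\frac12$.

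\begin{theorem}[Persistent current]\label{main}
For every $\epsilon>0$ there are $\beta_0,L_0,c>0$, depending only on
$d,s,\epsilon$, with the following property. Let $L\ge L_0$ be even, let
$\beta_0\le\beta\le\infty$, and let $w=(n,\dots,n)$ with $1\le n\le c\sqrt{\ln L}$.
Then the current $j(t)=\Tr\rho_w(t)(J_1+\dots+J_d)$ satisfies
$j(0)\ge cnL^{d-1}$ and
\begin{equation*}
j(t)\ \ge\ \Big(1-\frac{\sqrt2\,I_d}{s}-\epsilon\Big)\,j(0)
\qquad\text{for all}\quad|t|\le\exp\big(cL^{d-2}\ln L\big).
\end{equation*}
\end{theorem}

The reason behind this theorem is an almost conserved integer. To construct it,
consider the field
\begin{equation*}
\xi_x=a_x+(-1)^{x_1}a_x^* ,
\end{equation*}
which equals $2S^1_x$ or $2\ii S^2_x$ according to the parity of $x_1$. These
operators are normal and commute with each other. We can therefore speak of
configurations $\xi$, and every function of $\xi$ is an operator. Let
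$M=\lfloor L^{1/(2d^2)}\rfloor$ and $\T^d=(\mathbb R/\Z)^d$. The condensate profile
is
\begin{equation*}
u(y)=\sum_{l\in\Z^d,\ |l|_\infty\le M}\hat\xi_l\,\e^{2\pi\ii l\cdot y},\qquad
\hat\xi_l=\frac1V\sum_x\xi_x\e^{-2\pi\ii l\cdot x/L},\qquad y\in\T^d .
\end{equation*}
Given $m>0$, the circulation is the vector $W=(W_1,\dots,W_d)$ with
\begin{equation}\label{W}
W_i=W_i(v)=\frac1{2\pi}\int_{\T^d}\im\big(\bar v\,\partial_iv\big)\,\dd y,\qquad
v=\frac u{\max(|u|,m)} .
\end{equation}

\begin{theorem}[Quantised circulation]\label{circ}
For every $\epsilon>0$ there are $m,\beta_0,L_0,c>0$, depending only on
$d,s,\epsilon$, such that for even $L\ge L_0$, for $\beta_0\le\beta\le\infty$, and
for every $w\in\Z^d$ with $|w|\le c\sqrt{\ln L}$,
\begin{equation*}
\Tr\rho_w(t)\,\mathbf 1\big(|W-w|_\infty\le\epsilon\big)\ \ge\ 1-\epsilon
\qquad\text{for all}\quad|t|\le\exp\big(cL^{d-2}\ln L\big).
\end{equation*}
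\end{theorem}

The proof compares two free energies. The flow costs $O(|w|^2L^{d-2})$. We show
that the configurations on which $W$ is not close to $\Z^d$ cost at least
$cL^{d-2}\ln L$, and the dynamics has to pass through them in order to change $W$.

Several ingredients are borrowed. We use Gaussian domination from \cite{dls}, and
the sum rule of Kennedy, Lieb and Shastry \cite{kls}, which we need in \emph{every}
translation invariant ground state. The separation of winding sectors by a
logarithmic barrier is known in Ginzburg-Landau theory \cite{rs,almeida}, and
Lemma~\ref{top} is an elementary relative of the Jacobian estimate of \cite{js}.
That a bottleneck in a Gibbs state slows down quantum dynamics is the theme of
\cite{gkz,rpbk}. The main work here is to establish such a bottleneck for the
Hamiltonian \eqref{H}, and to pass from the circulation to the physical current.

Section~\ref{prel} collects the preliminaries. The two theorems are proved in
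section~\ref{proofs}. In section~\ref{disc} we extend them to a gas coupled to a
heat bath and list what remains open.

\section{Preliminaries}\label{prel}

We take $1<\beta<\infty$. All estimates are uniform in $\beta$, so the case
$\beta=\infty$ follows by a limit. Constants $C,c>0$ never depend on
$L,\beta,w,t$, and in this section they depend only on $d$ and $s$. For operators,
$\|\cdot\|_p$ is the Schatten norm. The lattice Laplacian $-\Delta$ has the symbol
$\cE_q=2d(1-\gamma_q)$. For $\phi:\Lambda\to\C$ of mean zero we write
$\|\phi\|_{-1}^2=(\phi,(-\Delta)^{-1}\phi)$, so that
$\|\phi\|^2\le4d\|\phi\|_{-1}^2$. Note that
\begin{equation}\label{gauge}
U_w^*a_xU_w=\e^{\ii k\cdot x}a_x,\qquad
U_w^*HU_w=H+\sum_i\big[(1-\cos k_i)T_i+J_i\sin k_i\big].
\end{equation}

\subsection{Gaussian Domination and Exponential Moments}

Put $\Phi(\phi)=\sum_x(S^1_x\re\phi_x+S^2_x\im\phi_x)$. The operators $S^1$ and
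$S^2$ can be represented simultaneously by real matrices. The theorem of Dyson,
Lieb and Simon \cite[Lemma~4.1 and Theorem~4.2]{dls} therefore gives, for every
$\phi$ of mean zero,
\begin{equation}\label{gd}
\Tr\e^{-\beta(H-\Phi(\phi))}\le Z\,\e^{\beta\|\phi\|_{-1}^2/2}.
\end{equation}

To obtain bounds which are uniform down to zero temperature, we replace the Gibbs
expectation of an operator $F\ge0$ by the weight
\begin{equation*}
\cN(F)=\big\|\rho^{1/2\beta}F\rho^{1/2\beta}\big\|_\beta .
\end{equation*}
It is monotone, subadditive and homogeneous. Let
$\cF(\sigma)=\Tr\sigma H+\beta^{-1}\Tr\sigma\ln\sigma$ be the free energy of a
state $\sigma$. For self-adjoint $G$ one has the Golden-Thompson inequality
$\Tr\e^{-\beta(H-G)}\le\Tr(\e^{-H/2}\e^G\e^{-H/2})^\beta$ \cite{araki}. Together
with the Gibbs variational principle it gives
\begin{equation}\label{var}
\cF(\sigma)-\cF(\rho)\ \ge\ \Tr\sigma G-\ln\cN(\e^G).
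\end{equation}
We need a converse to the Golden-Thompson inequality.

\begin{lemma}\label{rgt}
Let $G$ be self-adjoint and diagonal in a product basis. Suppose that changing the
basis vector at the site $x$ changes its eigenvalue by at most $\delta_x\le1$. Then
\begin{equation*}
\ln\cN(\e^G)\le\frac1\beta\ln\frac{\Tr\e^{-\beta(H-G)}}Z+C\sum_x\delta_x^2 .
\end{equation*}
\end{lemma}

\textit{Proof.} We have $\cN(\e^G)=Z^{-1/\beta}\|\e^{G/2}\e^{-H/2}\|_{2\beta}^2$.
The operator $\e^{G/2}\e^{-H/2}$ is the time-ordered exponential of
$G-\e^{tG}H\e^{-tG}$ over $0\le t\le\frac12$. Conjugation by $\e^{tG}$ multiplies
each matrix element of the bond term $\{x,y\}$ by a factor $\e^{t\delta}$ with
$|\delta|\le\delta_x+\delta_y$. Hence
\begin{equation*}
\e^{tG}H\e^{-tG}=H+t[G,H]+R_t,\qquad\|R_t\|\le C\sum_x\delta_x^2 .
\end{equation*}
The commutator is anti-self-adjoint, so it contributes unitary factors to the
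Trotter product. H\"older's inequality bounds the $2\beta$-norm of this product by
$(\Tr\e^{-\beta(H-G)})^{1/2\beta}\exp(\frac12\sup_t\|R_t\|)$. \hfill$\square$

\begin{lemma}\label{gauss}
\emph{(i)} If $\phi$ has mean zero, then
$\ln\cN(\e^{\Phi(\phi)})\le\frac12\|\phi\|_{-1}^2+C\|\phi\|^2$.

\emph{(ii)} Let $z=(z_1,\dots,z_N)$ be commuting normal operators, and let
$\Gamma\ge0$ be a matrix with $\|\Gamma\|<1$. If
$\ln\cN(\e^{\re(\alpha,z)})\le\frac12(\alpha,\Gamma\alpha)$ for all
$\alpha\in\C^N$, then $\ln\cN(\e^{|z|^2/2})\le\Tr\Gamma/(1-\|\Gamma\|)$.
\end{lemma}

\textit{Proof.} (i) The operator $\Phi(\phi)$ is a sum of one-site terms, and we
may take $\delta_x=2s|\phi_x|$. The terms with $\delta_x>1$ have total norm at most
$2s^2\|\phi\|^2$. Remove them, apply Lemma~\ref{rgt}, restore them in the trace,
and use \eqref{gd}.

(ii) Write
$\e^{|z|^2/2}=(2\pi)^{-N}\int\e^{\re(\alpha,z)-|\alpha|^2/2}\dd\alpha$.
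Subadditivity gives $\cN(\e^{|z|^2/2})\le\det(1-\Gamma)^{-1}$. \hfill$\square$

\begin{lemma}\label{fluct}
One has $\langle J_i\rangle=0$ and $\langle J_i^2\rangle\le CV$.
\end{lemma}

\textit{Proof.} In the occupation number basis $-H$ has non-negative entries and
$J_i$ has imaginary ones. This gives the first claim. The entries of
$H+(1-\cos\theta)T_i+J_i\sin\theta$ have the same moduli as those of $H$, so its
partition function is maximal at $\theta=0$. Two derivatives give
$\beta(J_i,J_i)\le\langle T_i\rangle\le CV$, where $(J_i,J_i)$ is the Duhamel
two-point function. The Falk-Bruch inequality (see \cite{dls,bu}), in the form
\begin{equation*}
\langle J_i^2\rangle\le(J_i,J_i)+\tfrac12\big(\beta(J_i,J_i)\,
\langle[J_i,[H,J_i]]\rangle\big)^{1/2},
\end{equation*}
gives the second claim, because the double commutator has norm at most $CV$.
\hfill$\square$

\subsection{Local Order at Low Energy}

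Let $-d\kappa$ be the ground state energy per site in the thermodynamic limit. A
product trial state gives $\kappa\ge s^2$. Define $m_*>0$ by
\begin{equation}\label{mstar}
m_*^2=\kappa-I_d\sqrt{\kappa/2},\qquad\text{so that}\qquad
\frac{2m_*^2}\kappa-1\ge1-\frac{\sqrt2\,I_d}s .
\end{equation}
For even $\ell$, let $(\chi\xi)_x$ be the average of $\xi$ over the cube
$x+[0,\ell)^d$, and let $\hat\chi(q)$ be the Fourier multiplier of $\chi$. For a box
$Q$, let $H_Q$ be the Hamiltonian with free boundary conditions. Let $Y_Q$ be the
sum of $|(\chi\xi)_x|^2$ over those $x$ whose cube lies in $Q$.

\begin{lemma}\label{local}
Let $0<m_1<m_*$. For every sufficiently large even $\ell$ there is $\tau>0$ with
the following property. If all sides of $Q$ exceed $1/\tau$, and $\sigma$ is a state
with $\Tr\sigma H_Q\le\inf\mathrm{spec}\,H_Q+\tau|Q|$, then
$\Tr\sigma Y_Q\ge m_1^2|Q|$.
\end{lemma}

\textit{Proof.} Let $\omega$ be any translation invariant state on $\Z^d$ with
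energy $-d\kappa$ per site. For $\alpha=1,2$ define positive even measures
$\mu_\alpha$ by $\omega(S^\alpha_0S^\alpha_x)=\int\e^{\ii q\cdot x}\dd\mu_\alpha(q)$.
We claim that on $\{q\ne0\}$
\begin{equation}\label{ir}
\dd\mu_1\le\frac12\sqrt{\frac{b_q}{\cE_q}}\,\frac{\dd q}{(2\pi)^d},\qquad
b_q=2\sum_i\big[\omega(S^2_0S^2_{e_i})-\omega(S^3_0S^3_{e_i})\cos q_i\big]\ge0,
\end{equation}
and likewise with $1$ and $2$ interchanged.

To see this, let $E_0$ be the ground state energy on $\Lambda$. The limit
$\beta\to\infty$ of \eqref{gd} is the operator inequality
\begin{equation}\label{gd0}
H-E_0\ge\Phi(\phi)-\tfrac12\|\phi\|_{-1}^2 .
\end{equation}
The restriction of $\omega$ to $[0,L)^d$ is a state on $\Lambda$ with energy
$E_0+o(V)$. Let $h$ be real and finitely supported, and put $X=\Phi(-\Delta h)$.
Take translates $h_z,X_z$ along a fixed sublattice, so sparse that no bond meets the
supports of two different $X_z$. For small $t$ and signs $y_z=\pm1$ put
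\begin{equation*}
K_y=\prod_z\big((1+ty_zX_z)/2\big)^{1/2},\qquad\sum_yK_y^2=1 .
\end{equation*}
Let $\theta>0$. Apply \eqref{gd0} to $\phi=-\theta t\sum_zy_z\Delta h_z$, multiply
by $K_y$ on both sides, and sum over $y$. We have
\begin{equation*}
\sum_yK_y\,y_zX_z\,K_y=tX_z^2,\qquad
\sum_yK_yHK_y=H+\sum_z\Big(\frac{t^2}8[X_z,[H,X_z]]+O(t^3)\Big).
\end{equation*}
Take the expectation in $\omega$, and let first $L\to\infty$ and then $t\to0$. The
result is
\begin{equation*}
\theta\,\omega(X^2)\le\tfrac18\,\omega([X,[H,X]])+\tfrac12\theta^2\|\nabla h\|^2 .
\end{equation*}
In Fourier variables this reads
\begin{equation*}
\int\cE_q^2|\hat h|^2\,\dd\mu_1\le\int\cE_q^2|\hat h|^2
\Big(\frac{b_q}{8\theta}+\frac\theta{2\cE_q}\Big)\frac{\dd q}{(2\pi)^d}.
\end{equation*}
The functions $|\hat h|^2$ are dense among the even non-negative continuous
functions. So the corresponding inequality between measures holds on $\{q\ne0\}$,
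for every $\theta>0$. This forces $b_q\ge0$, and optimising over $\theta$ gives
\eqref{ir}.

Next we apply the sum rule of \cite{kls}. Average $\omega$ over the permutations of
the coordinates and over the spin rotations about the third axis. This does not
change $\mu_1(\{0\})+\mu_2(\{0\})$. In the averaged state
$b_q=2d(\kappa/2-e\gamma_q)$ with $e=\omega(S^3_0S^3_{e_1})$, and $b_q\ge0$ implies
$-e\le\kappa/2$. Using \eqref{ir} where $\gamma_q>0$, we get
\begin{equation*}
\frac\kappa2=\int\gamma_q\,\dd\mu_\alpha\le\mu_\alpha(\{0\})
+\frac12\sqrt{\frac\kappa2}\,I_d .
\end{equation*}
Hence $\mu_1(\{0\})+\mu_2(\{0\})\ge m_*^2$ for every $\omega$.

Write $(\chi\xi)_x=A_x+B_x$, where $A_x$ and $B_x$ are the averages of $a_y$ and of
$(-1)^{y_1}a_y^*$ over the cube. We have just shown that
$\omega(A_0^*A_0)\ge m_*^2-C\ell^{-d}$. Since $\hat\chi(\pi e_1)=0$, the bound
\eqref{ir} gives
\begin{equation*}
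\omega(B_0^*B_0)\le C\int|\hat\chi(q+\pi e_1)|^2\cE_q^{-1/2}\dd q+C\ell^{-d},
\end{equation*}
which tends to zero as $\ell\to\infty$. For $\delta>0$ we have
\begin{equation*}
|(\chi\xi)_x|^2\ge O_x:=(1-\delta)A_x^*A_x-\delta^{-1}B_x^*B_x ,
\end{equation*}
and the $O_x$ are translates of $O_0$. For small $\delta$ and large $\ell$, we
conclude that $\omega(O_0)>m_1^2$ for every $\omega$.

Suppose that the assertion fails for such an $\ell$ along a sequence $\tau\to0$.
Average the offending states over the translations in their boxes, and take a weak
limit point. It is translation invariant, has energy $-d\kappa$ per site, and
satisfies $\omega(O_0)\le m_1^2$. This is a contradiction. \hfill$\square$

\subsection{Winding Numbers}

Let $W_i(v)$ be the integral in \eqref{W}. An integration by parts shows that for
$v,v'\in H^1(\T^d;\C)$
\begin{equation}\label{lip}
|W_i(v)-W_i(v')|\le\|v-v'\|_2\,\big(\|\nabla v\|_2+\|\nabla v'\|_2\big).
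\end{equation}

\begin{lemma}\label{top}
Let $M$ be large and $1\le D\le\ln M$. Suppose that $|v|\le1$, that
$\|\nabla v\|_2^2\le D$, and that the set $\{|v|<1\}$ has measure at most $D/M^2$.
Then $\mathrm{dist}(W_i(v),\Z)\le CD/\ln M$.
\end{lemma}

\textit{Proof.} Take $i=1$ and put $\vartheta=D/\ln M$. Fix a smooth compactly
supported function $\varphi$ with $0\le\varphi\le1$ and $\varphi=1$ on the unit
ball. Let $v_N$ have the Fourier coefficients $\varphi(l/N)\hat v_l$. Then
$|v_N|\le C$, $|\nabla v_N|\le CN$ and $\|\nabla v_N\|_2^2\le D$. Summing over the
powers $N$ of $2$,
\begin{equation*}
\sum_NN^2\|v-v_N\|_2^2\le\sum_l|\hat v_l|^2\sum_{N<|l|}N^2\le CD .
\end{equation*}
So there is an $N\in[M^{1/4},M^{1/2}]$ with $\|v-v_N\|_2^2\le C\vartheta/N^2$. For
this $N$ the set $\mathcal B=\{|v_N|<3/4\}$ has measure at most $C\vartheta/N^2$.

Let $g:\C\to\C$ be smooth, with $|g|\le1$ and $g(z)=z/|z|$ for $|z|\ge1/2$. Put
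$\tilde v=g(v_N)$. Then $\|\tilde v-v\|_2^2\le C\vartheta/N^2$, and \eqref{lip}
gives $|W_1(\tilde v)-W_1(v)|\le C\sqrt{\vartheta D}/N\le C\vartheta$.

The one-form $\im(\bar{\tilde v}\,\dd\tilde v)$ is closed outside $\mathcal B$, and
its exterior derivative is bounded by $CN^2$. Let $\nu(y')$, $y'\in\T^{d-1}$, be its
integral along the closed line $\T\times\{y'\}$, divided by $2\pi$. Then
$\|\nabla\nu\|_{L^1}\le CN^2|\mathcal B|\le C\vartheta$. The mean of $\nu$ is
$W_1(\tilde v)$, so Poincar\'e's inequality gives
$\|\nu-W_1(\tilde v)\|_{L^1}\le C\vartheta$.

A line which meets $\{|v_N|<1/2\}$ has length at least $c/N$ in $\mathcal B$. Such
lines have measure at most $C\vartheta/N\le1/2$. On all other lines $|\tilde v|=1$,
and $\nu$ is an integer. The claim follows. \hfill$\square$

\section{Proofs of the Main Results}\label{proofs}

Fix a small $\eta>0$, and take $m=m_*-3\eta$ in \eqref{W}. From now on constants may
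depend on $\eta$. The symbol $o(1)$ refers to $L\to\infty$, uniformly in
$\beta,w,t$ in the stated ranges. Put $\zeta_x=(-1)^{x_1}$. For $p\in\Z^d$ define
\begin{equation*}
\cD_p=\int_{\T^d}\big|\nabla(\e^{2\pi\ii p\cdot y}u)\big|^2\dd y
=4\pi^2\sum_{|l|_\infty\le M}|l+p|^2|\hat\xi_l|^2,\qquad
G_p=\frac{1-\eta}2L^{d-2}\cD_p .
\end{equation*}
The function $mv$ is the nearest-point projection of $u$ on a disc, and this
projection is a contraction which commutes with rotations. Hence
$\cD_p\ge m^2\|\nabla(\e^{2\pi\ii p\cdot y}v)\|_2^2$. Since $|v|\le1$, the
Cauchy-Schwarz inequality gives
\begin{equation}\label{stiff}
\cD_p\ge4\pi^2m^2\,\big|W+p\|v\|_2^2\big|^2 .
\end{equation}
Moreover $\|\nabla u\|_2\le CM$. By \eqref{lip}, altering $\xi$ on a set $X$ of
sites changes $W$ by at most
\begin{equation}\label{slow}
CM\sqrt{|X|/V}.
\end{equation}

Our first lemma bounds the free energy from below by the gradient energy of the
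profile, also after a further phase has been imprinted.

\begin{lemma}\label{free}
For large $L$ and $|p|\le M$ one has $\ln\cN(U_p\e^{G_p}U_p^*)\le CM^d$.
Consequently every state $\sigma$ satisfies
\begin{equation}\label{cost}
\cF(U_p\sigma U_p^*)-\cF(\rho)\ge\Tr\sigma G_p-CM^d .
\end{equation}
\end{lemma}

\textit{Proof.} Put $\lambda_l=2\pi|l+p|\sqrt{(1-\eta)L^{d-2}}$ and
$z_l=\lambda_lU_p\hat\xi_lU_p^*$. Then $|z|^2/2=U_pG_pU_p^*$. By \eqref{gauge},
$\re(\alpha,z)=\Phi(\phi)$, where
\begin{equation*}
\phi_x=\e^{2\pi\ii p\cdot x/L}\big(f_x+\zeta_x\bar f_x\big),\qquad
f_x=\frac1V\sum_l\alpha_l\lambda_l\,\e^{2\pi\ii l\cdot x/L}.
\end{equation*}
We have $\|f\|^2\le C(M/L)^2|\alpha|^2=o(1)|\alpha|^2$. The first part of $\phi$ has
the Fourier modes $q=2\pi(l+p)/L$. The mode $q=0$ has the coefficient zero, and on
the others $\cE_q=(1+o(1))|q|^2$. The second part has its modes near $\pi e_1$,
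where $\cE_q\ge1$. So $\phi$ has mean zero, and
\begin{equation*}
\|\phi\|_{-1}^2\le(1-\eta+o(1))|\alpha|^2,\qquad\|\phi\|^2=o(1)|\alpha|^2 .
\end{equation*}
Lemma~\ref{gauss} with $\Gamma=1-\eta/2$ gives the first claim. The second follows
from \eqref{var}. \hfill$\square$

Let $1\le D\le\ln L$. We call a configuration \emph{regular} if
\begin{equation*}
\cD_0\le D\qquad\text{and}\qquad\big|\{y\in\T^d:|u(y)|<m\}\big|\le D/M^2 .
\end{equation*}
Let $\irr$ be the projection on the remaining configurations. The next lemma is the
free energy barrier.

\begin{lemma}\label{barrier}
There are $\beta_0,c_1>0$, independent of $D$, such that for $\beta\ge\beta_0$ and
large $L$
\begin{equation*}
\cN(\irr)\le\exp\big(-c_1DL^{d-2}\big).
\end{equation*}
\end{lemma}

\textit{Proof.} Since $M^d=o(L)$, Lemma~\ref{free} with $p=0$ shows that the event
$\cD_0>D$ has weight at most $\exp(-cDL^{d-2})$. It remains to treat the set where
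$|u|<m$.

Partition $\Lambda$ into boxes $Q$ whose sides lie between $r=\lfloor L/M^d\rfloor$
and $2r$. There are at most $C\sqrt L$ boxes, and $|Q|\ge cL^{d-1/2}$. To each box
corresponds a rescaled box in $\T^d$. From $\|u\|_2\le2s$ we get
$|\nabla u|\le CM^{1+d/2}$. Hence $u$ varies by at most $CM^{-1/2}=o(1)$ on each
rescaled box.

\textit{Step 1: every box is ordered on the microscopic scale.} Let $m_2=m+2\eta$
and fix $m_1\in(m_2,m_*)$. Take $\ell,\tau$ as in Lemma~\ref{local}. A further lower
bound on $\ell$, depending only on $d,s,\eta$, is imposed in Step~2. Put
$G=\lambda(m_2^2|Q|-Y_Q)$ with a small $\lambda>0$. Distinguishing whether or not a
state satisfies the energy condition of Lemma~\ref{local}, we find
\begin{equation*}
\inf\mathrm{spec}(H_Q-G)-\inf\mathrm{spec}\,H_Q
\ge\min\big\{\lambda(m_1^2-m_2^2),\ \tau-\lambda m_2^2\big\}|Q|=c\lambda|Q| .
\end{equation*}
Now remove the bonds between $Q$ and its complement. This changes $H$ by $o(|Q|)$
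in norm and makes the traces factorise. Therefore
\begin{equation*}
\frac1\beta\ln\frac{\Tr\e^{-\beta(H-G)}}Z
\le\Big(-c\lambda+\frac{\ln(2s+1)}\beta+o(1)\Big)|Q| .
\end{equation*}
Lemma~\ref{rgt} applies with $\delta_x=C\lambda$ on $Q$ and $\delta_x=0$ elsewhere,
and it adds $C\lambda^2|Q|$. Choose $\lambda$ small and then $\beta_0$ large. We
obtain
\begin{equation*}
\cN\big(\mathbf 1(Y_Q\le m_2^2|Q|)\big)\le\cN(\e^G)\le\e^{-c|Q|}.
\end{equation*}
Summed over all boxes, this is much smaller than $\exp(-DL^{d-2})$.

\textit{Step 2: the order passes to the profile.} Let $P$ be the projection on the
Fourier modes $|l|_\infty\le M$, so that $(P\xi)_x=u(x/L)$. Put $R=\chi-P$. Its
multiplier $\hat R(q)$ vanishes at $q=0$ and at $q=\pi e_1$. Let $A$ be a union of
boxes and $\alpha\in\C^A$. Then $\re(\alpha,R\xi)=\Phi(f+\zeta\bar f)$ with
$f=R^*\alpha$, and both $f$ and $\zeta\bar f$ have mean zero. By
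Lemma~\ref{gauss}(i),
\begin{equation*}
\ln\cN\big(\e^{\re(\alpha,R\xi)}\big)\le\tfrac12(\alpha,\Gamma_0\alpha),\qquad
\hat\Gamma_0(q)=C_0|\hat R(q)|^2\Big(\frac1{\cE_q}+\frac1{\cE_{q+\pi e_1}}\Big).
\end{equation*}
Here $C_0$ depends only on $d$ and $s$, and $\hat\Gamma_0=0$ at the two exceptional
modes.

On the range of $P$ we have $|\hat R(q)|\le C\ell|q|$. On the other modes
$\hat R=\hat\chi$ and $\cE_q\ge c(M/L)^2$. In addition
$|\hat\chi(q)|^2\le\cos^2(q_1/2)\le\cE_{q+\pi e_1}/4$. It follows that
$\|\Gamma_0\|\le C(L/M)^2$, and that the diagonal entries of $\Gamma_0$ converge as
$L\to\infty$ to
\begin{equation*}
C_0\int|\hat\chi(q)|^2\Big(\frac1{\cE_q}+\frac1{\cE_{q+\pi e_1}}\Big)
\frac{\dd q}{(2\pi)^d}.
\end{equation*}
Since $d\ge3$, this tends to zero as $\ell\to\infty$, by dominated convergence. Fix
$\ell$ so large that it is less than $\eta^2/16$. Put
$\theta=1/(2\|\Gamma_0\|)\ge c(M/L)^2$. Lemma~\ref{gauss}(ii), applied to
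$z=\sqrt\theta\,\mathbf 1_AR\xi$, gives
$\ln\cN(\e^{|z|^2/2})\le\theta\eta^2|A|/4$ for large $L$. Hence
\begin{equation}\label{mid}
\cN\big(\mathbf 1(\|\mathbf 1_AR\xi\|^2\ge\eta^2|A|)\big)
\le\exp\big(-c|A|M^2/L^2\big).
\end{equation}

Suppose now that $Y_Q>m_2^2|Q|$ for all boxes, and that $\{|u|<m\}$ has measure
larger than $D/M^2$. Let $A$ be the union of the boxes whose rescalings meet this
set. Then $|A|\ge DV/M^2$. On $A$ we have $|P\xi|\le m+\eta$, whereas
$\|\mathbf 1_A\chi\xi\|^2\ge(m+2\eta)^2|A|$. So the event in \eqref{mid} occurs for
this $A$, and its weight is at most $\exp(-cDL^{d-2})$. There are at most
$2^{C\sqrt L}$ possible sets $A$, and summing over them completes the proof.
\hfill$\square$

The weight $\cN$ refers to equilibrium. The following lemma transfers it to the
moving gas, after a small error has been filtered out of the initial state.

\begin{lemma}\label{filter}
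For every $\Omega>0$ there is an operator $\sigma\ge0$ with
\begin{equation}\label{close}
\|\sigma-\rho_w(0)\|_1\le2\e^{-\Omega/2}+C|w|^2L^{d-2}/\Omega
\end{equation}
such that $\sigma(t)=\e^{-\ii tH}\sigma\e^{\ii tH}$ satisfies
$\Tr\sigma(t)F\le\e^\Omega\cN(F)$ for all $t$ and all $F\ge0$.
\end{lemma}

\textit{Proof.} In an eigenbasis of $H$ define
\begin{equation*}
U'_{ab}=\frac{(U_w)_{ab}}{1+\e^{E_a-E_b-\Omega}},\qquad\sigma=U'\rho\,U'^* .
\end{equation*}
For every real $x$ we have
$0\le1-(1+\e^{x-\Omega})^{-1}\le\e^{-\Omega/2}+2|x|/\Omega$. Hence
\begin{equation*}
\|(U_w-U')\rho^{1/2}\|_2\le\e^{-\Omega/2}
+\frac2\Omega\,\|(U_w^*HU_w-H)\rho^{1/2}\|_2 .
\end{equation*}
By \eqref{gauge} and Lemma~\ref{fluct}, the last norm is at most
$C(|k|^2V+|k|\sqrt V)\le C|w|^2L^{d-2}$. Since $\|U'\rho^{1/2}\|_2\le1$, this proves
\eqref{close}.

Next we use
\begin{equation*}
\frac{\e^{x/2}}{1+\e^{x-\Omega}}=\frac{\e^{\Omega/2}}{2\cosh((x-\Omega)/2)}
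=\e^{\Omega/2}\int\frac{\e^{\ii t(x-\Omega)}}{2\cosh\pi t}\,\dd t .
\end{equation*}
It expresses $\e^{H/2}U'\e^{-H/2}$ as an integral of the unitaries
$\e^{\ii tH}U_w\e^{-\ii tH}$, and gives
$\|\e^{H/2}U'\e^{-H/2}\|\le\e^{\Omega/2}$. With $\beta'=\beta/(\beta-1)$ we have
$\rho^{-1/2\beta}U'\rho^{1/2}=(\e^{H/2}U'\e^{-H/2})\rho^{1/2\beta'}$. Therefore
\begin{equation}\label{renyi}
\big\|\rho^{-1/2\beta}\sigma\rho^{-1/2\beta}\big\|_{\beta'}\le\e^\Omega .
\end{equation}
The left side is invariant under the dynamics, and H\"older's inequality gives the
claim. \hfill$\square$

\medskip
\textit{Proof of Theorem~\ref{circ}.} Let $\eta<1/8$. Take $D=c_2\ln L$, with
$c_2>0$ so small that Lemma~\ref{top}, applied with $D\max(1,m^{-2})$ in place of
$D$, gives
\begin{equation}\label{quant}
\mathrm{dist}(W_i,\Z)\le\eta\quad(1\le i\le d)\qquad
\text{on every regular configuration.}
\end{equation}
This is possible because $\ln M$ is comparable to $\ln L$. On regular
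configurations we also have $\|v\|_2^2\ge1-D/M^2$, so that $w\|v\|_2^2=w+o(1)$.

Take $\Omega=\frac12c_1DL^{d-2}$ in Lemma~\ref{filter}. Choose the constant $c$ of
the theorem so small that the right side of \eqref{close} is at most $\eta$, and
that $cL^{d-2}\ln L\le\Omega/2$. Lemmas~\ref{barrier} and~\ref{filter} give
\begin{equation}\label{rare}
\Tr\sigma(t)\irr\le\e^{-\Omega}\qquad\text{for all }t .
\end{equation}
Let $\Pi=\mathbf 1(|W-w|_\infty\le\frac12)$.

We first consider $t=0$. Apply \eqref{cost} with $p=-w$ to the state $\rho_w(0)$.
The left side vanishes, so $\Tr\rho_w(0)\cD_{-w}\le CM^dL^{2-d}=o(1)$. By
\eqref{stiff}, $\cD_{-w}\ge c$ on the regular configurations outside $\Pi$. By
\eqref{close} and \eqref{rare}, the irregular ones have probability at most
$\eta+o(1)$. Hence $\Tr\rho_w(0)\Pi\ge1-\eta-o(1)$, and
$\Tr\sigma\Pi\ge1-2\eta-o(1)$.

A non-zero matrix element of $[H,\Pi]$ connects two configurations which differ at
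no more than two sites, and of which exactly one belongs to $\Pi$. By \eqref{slow},
both have $|W-w|_\infty\in[\frac14,\frac34]$. By \eqref{quant}, both are irregular.
Thus $[H,\Pi]=\irr[H,\Pi]\irr$, and
\begin{equation*}
\Big|\frac{\dd}{\dd t}\Tr\sigma(t)\Pi\Big|\le2\|H\|\Tr\sigma(t)\irr
\le CV\e^{-\Omega}.
\end{equation*}
For $|t|\le\e^{\Omega/2}$ we get $\Tr\sigma(t)\Pi\ge1-2\eta-o(1)$. Use \eqref{rare}
once more, and return from $\sigma(t)$ to $\rho_w(t)$, whose distance in trace norm
does not depend on $t$. For large $L$ we obtain
\begin{equation}\label{sector}
\Tr\rho_w(t)\,\Pi\,(1-\irr)\ge1-4\eta .
\end{equation}
On this event $|W-w|_\infty\le\eta$, by \eqref{quant}. It remains to take
$\eta\le\epsilon/4$. \hfill$\square$

\medskip
\textit{Proof of Theorem~\ref{main}.} We imprint the same phase a second time, at
time $t$. If the current had decayed, this would cost little free energy. But it
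doubles the circulation, which is expensive by Lemma~\ref{free}.

Put $k_0=2\pi n/L$ and $J=\sum_iJ_i$. For $w=(n,\dots,n)$, formula \eqref{gauge}
gives
\begin{equation*}
U_w^*HU_w=H\cos k_0+J\sin k_0,\qquad U_w^*JU_w=J\cos k_0-H\sin k_0 .
\end{equation*}
By Lemma~\ref{fluct}, $j(0)=-\langle H\rangle\sin k_0$ and
$\Tr\rho_w(t)H=\langle H\rangle\cos k_0$. The Gibbs variational principle gives
\begin{equation*}
ds^2-\beta^{-1}\ln(2s+1)\le-\langle H\rangle/V\le d\kappa+o(1).
\end{equation*}
So $j(0)\ge cnL^{d-1}$ if $\beta_0$ is large, and
\begin{equation}\label{j0}
j(0)\sin k_0\le(\kappa+o(1))\,dVk_0^2 .
\end{equation}
The states $\rho$ and $U_w\rho_w(t)U_w^*$ have the same entropy. Hence
\begin{equation}\label{ident}
\cF\big(U_w\rho_w(t)U_w^*\big)-\cF(\rho)
=\langle H\rangle(\cos^2k_0-1)+j(t)\sin k_0=\big(j(0)+j(t)\big)\sin k_0 .
\end{equation}
On the event in \eqref{sector}, every component of $W+w\|v\|_2^2$ is at least
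$2n(1-\eta)$. So \eqref{stiff} gives $\cD_w\ge16\pi^2m^2dn^2(1-\eta)^2$ there. By
\eqref{cost} with $p=w$, the quantity \eqref{ident} is at least
\begin{equation}\label{low}
2(1-\eta)^3(1-4\eta)\,m^2\,dVk_0^2-CM^d .
\end{equation}
Here $Vk_0^2=4\pi^2n^2L^{d-2}$ is much larger than $M^d$. Dividing by \eqref{j0},
we find
\begin{equation*}
1+\frac{j(t)}{j(0)}\ge\frac{2(1-\eta)^3(1-4\eta)(m_*-3\eta)^2}\kappa-o(1).
\end{equation*}
For small $\eta$, the theorem now follows from \eqref{mstar}. \hfill$\square$

\section{Discussion}\label{disc}

The persistence of the current does not rely on the gas being isolated. Fix
$\beta_0\le\beta<\infty$. Replace the Schr\"odinger evolution by a completely
positive, trace preserving semigroup which leaves $\rho$ invariant. Suppose that
its generator on observables has the form $\sum_X\mathcal L_X+\mathcal R$. Here
$\mathcal L_X$ acts only on a set $X$ of at most $L^{d-1}$ sites and satisfies
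$\mathcal L_X(1)=0$, and in completely bounded norm
$\sum_X\|\mathcal L_X\|\le L^{2d}$ and $\|\mathcal R\|\le\delta$. The remainder
$\mathcal R$ allows for the tails of quasi-local jump operators. Then both theorems
hold for
\begin{equation*}
0\le t\le\min\big\{c/\delta,\ \exp(cL^{d-2}\ln L)\big\}.
\end{equation*}

Three changes in the proofs are needed. First, the left side of \eqref{renyi} and
the trace distance in \eqref{close} do not increase in time. For the former this is
the monotonicity of the sandwiched R\'enyi divergence \cite{fl}. So \eqref{rare}
remains valid.

Second, fix the configuration outside $X$. Then $\Pi$ is either constant as a
function of the configuration in $X$, or all these configurations are irregular, by
\eqref{slow} and \eqref{quant}. Hence
$\mathcal L_X(\Pi)=\irr\mathcal L_X(\Pi)\irr$, and $\Tr\sigma(t)\Pi$ changes at a
rate of at most $L^{2d}\e^{-\Omega}+\delta$. This gives \eqref{sector}, with
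$5\eta$ in place of $4\eta$.

Third, $\cF(\rho_w(t))$ does not increase. The left side of \eqref{ident} is
therefore at most $(\kappa+o(1))dVk_0^2+j(t)\sin k_0$. Comparison with \eqref{low}
and \eqref{j0} gives the same bound on $j(t)/j(0)$ as before.

Next we comment on the scales. A vortex which spans the box has an energy of order
$L^{d-2}\ln L$, so we expect the exponent in our theorems to have the right order.
We have not proved an upper bound on the lifetime. The velocity of the flow tends
to zero with $L$, as does Feynman's critical velocity \cite{feynman}. At a fixed
velocity the flow is expected to decay by the nucleation of vortex rings, in a time
which does not grow with the volume \cite{langer}. The current in
Theorem~\ref{main} is nevertheless large. It is at least of order $L^{d-1}$, whereas
its equilibrium fluctuations are at most of order $L^{d/2}$, by Lemma~\ref{fluct}.

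The guaranteed fraction of the current is far from optimal. It is about $0.01$ for
$d=3$, $s=\frac12$, about $0.5$ for $d=3$, $s=1$, and it tends to one as
$s\to\infty$. Only its positivity for $d=3$, $s=\frac12$ is sensitive to the third
decimal of $I_3$. Theorem~\ref{circ} needs merely $m_*>0$, and it holds for flow in
any direction. We restricted Theorem~\ref{main} to the diagonal so that the kinetic
energies $T_i$ enter \eqref{ident} only through their sum.

Finally, our results concern the lattice gas at half filling, because \eqref{gd}
rests on reflection positivity. Persistent currents at other fillings, in two
dimensions, and for the continuous gases of \cite{lvz,oai} are not established
here. The two inputs which would have to be replaced are the Gaussian bound of
Lemma~\ref{gauss}(i) and the local order of Lemma~\ref{local}.

\end{document}
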